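\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{maintheorem}{Theorem}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\shB}{\mathcal{B}}
\newcommand{\shD}{\mathcal{D}}
\newcommand{\shE}{\mathcal{E}}
\newcommand{\shF}{\mathcal{F}}
\newcommand{\shH}{\mathcal{H}}
\newcommand{\shM}{\mathcal{M}}
\newcommand{\shN}{\mathcal{N}}
\newcommand{\shP}{\mathcal{P}}
\newcommand{\shV}{\mathcal{V}}
\renewcommand{\O}{\mathcal{O}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Syz}{\operatorname{Syz}}
\newcommand{\dR}{\mathrm{dR}}
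\newcommand{\can}{\mathrm{can}}
\newcommand{\ra}{\rightarrow}
\numberwithin{equation}{section}

\begin{document}

\title{Miyaoka's problem on the generic curve}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $C$ be a very general complex curve of genus at least three. We show that, in every rank, the moduli space of stable bundles with trivial determinant on $C$ has a dense Zariski open subset all of whose points are strongly stable modulo almost all prime numbers. For these bundles this answers the questions of Miyaoka and Shepherd-Barron. The theorem comes from a criterion, valid for any family of curves of genus at least three, which controls all Frobenius pull-backs in all large characteristics by a finite condition in characteristic zero.
\end{abstract}

\maketitle

\section*{Introduction}

Let $C$ be a smooth projective curve over a finitely generated domain $R$ of characteristic zero, and let $\shE$ be a vector bundle on $C$ which is semistable on the generic fiber. Let $S$ be the set of prime ideals of $R$ of positive residue characteristic, maximal or not, at which $\shE$ is strongly semistable. This means that all Frobenius pull-backs are semistable. Miyaoka asked whether $S$ is dense in $\Spec R$ \cite[Problem 5.4]{miyaoka}.

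Shepherd-Barron asked whether one can even take almost all characteristics \cite{shepherdbarron}. Brenner showed that one cannot, using $\Syz(X^2,Y^2,Z^2)$ on Fermat curves \cite{brenner}. In higher dimension there are positive results for bundles which are not projectively flat \cite{shepherdbarron,langerreduction}, but on a curve every stable bundle is projectively flat. The positive results on curves of genus $\geq 2$ that I know from the literature concern special bundles, such as those of \cite{brinkmannkaid}, or the generic point of the moduli space \cite{ducrohetmehta}. The difficulty is that each prime and each power of the Frobenius excludes another closed subset of the moduli space. A priori these countably many subsets could contain every bundle which is algebraic over the field of definition of the curve.

We show here that on the generic curve it is enough to exclude a single proper closed subset. A complex curve is \emph{very general} if it lies over the generic point of $\shM_{g,\QQ}$. A bundle on a complex curve is \emph{strongly stable modulo almost all primes} if, for a model over a finitely generated ring $R \subset \CC$ and all but finitely many $p$, all its Frobenius pull-backs are geometrically stable at the minimal primes over $pR$. This does not depend on the model, and it implies that $S$ is dense.

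\begin{maintheorem}
Let $C$ be a very general complex curve of genus $g \geq 3$ and let $r \geq 2$. The moduli space of stable bundles of rank $r$ with trivial determinant on $C$ has a dense Zariski open subset $U$ such that every bundle in $U$ is strongly stable modulo almost all primes.
\end{maintheorem}

Behind this is a criterion for arbitrary families of curves (Theorem \ref{criterion}). The Kodaira-Spencer classes of the family define quadratic forms on the space of Higgs fields of $\shE$. If this system of forms is stable and $\shE$ is very stable, then $\shE$ is strongly stable modulo almost all primes, unless it is flat on the total space of the family. The method needs the curve to move. I do not settle Miyaoka's problem for curves over number fields, nor for the bundles outside $U$.

The idea is as follows. A Frobenius pull-back, with its canonical connection, solves the isomonodromy equations. If it leaves a given open set of bundles, then it lies on one of finitely many invariant subvarieties $Z$ of the moduli space of connections, and these come from characteristic zero. In rank less than $2\sqrt{g+1}$ a general isomonodromic deformation is semistable, but in large rank this fails \cite{landesmanlitt}, and I know of no classification of the possible $Z$. We play two estimates against each other instead. By a topological argument, only a small part of $Z$ consists of Frobenius pull-backs, so the $p$-curvature takes many directions near such a point. The $p$-curvature of the isomonodromy foliation turns these directions into an isotropic subspace of the tangent space of $Z$ which is too large.

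Several ingredients are due to others. The trace pairing on Higgs fields is used in a similar role by Landesman and Litt \cite{landesmanlitt}. Lemma \ref{pcurvature} is a form, for curves, of the non-abelian version of Katz's $p$-curvature formula, see Lam and Litt \cite{lamlitt}. The degeneration of isomonodromy to the Hitchin flow is described by Chen \cite{chen}. Bounding complete subvarieties by the vanishing of a power of an ample class, as in Lemma \ref{dimension}, is a device familiar from the moduli of curves and of abelian varieties.

\section{Main results}

Fix $g \geq 3$ and $r \geq 2$, and put $D=(r^2-1)(g-1)$. Let $Y=\Spec R$ be integral and smooth over $\ZZ[1/r!]$, and let $C \ra Y$ be a smooth projective family of connected curves of genus $g$, with relative canonical bundle $\omega$. After an \'etale base change we may assume that there is a section $c_0$. We will often shrink $Y$. For almost all $p$ this does not remove any generic point of the fiber $Y_p$. Unless stated otherwise, bundles have rank $r$ and a trivialized determinant, and connections respect the trivialization. We write $\ad \shE$ for the bundle of trace-free endomorphisms and $F$ for the absolute Frobenius.

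Lift a derivation $\partial$ of $R$ to derivations $\partial_i$ on an affine cover of $C$. The vertical vector fields $\kappa_{ij}=\partial_i-\partial_j$ represent its Kodaira-Spencer class. Let $\shE$ be a stable bundle on a geometric fiber $C_y$. The space $W=H^0(\ad \shE \otimes \omega)$ of Higgs fields has dimension $D$ and is dual to $H^1(\ad \shE)$. The map $\phi \mapsto [\phi(\kappa_{ij})]$ from $W$ to $H^1(\ad \shE)$ corresponds to the symmetric form
$$Q_\partial(\phi,\phi')=\langle [\kappa_{ij}], \tr(\phi\phi') \rangle \, .$$
We call $\shE$ \emph{regular} if it is stable and the following two conditions hold.
\begin{enumerate}
\item $W$ contains no nilpotent element except $0$, that is, $\shE$ is very stable.
\item If $W_1,W_2 \subseteq W$ are non-zero subspaces with $Q_\partial(W_1,W_2)=0$ for all $\partial$, then $\dim W_1+\dim W_2<D$.
\end{enumerate}
Regularity is open in families, since Grassmannians are proper. By (1) the characteristic polynomial is a finite, hence surjective, map from $W$ to the $D$-dimensional space $\shB=\bigoplus_{i=2}^r H^0(\omega^i)$. By (2) the forms $Q_\partial$ have no common kernel. Throughout this section we assume that the geometric generic fiber carries a regular bundle.

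Let $\shN \ra Y$ be the stack of stable connections $(\shV,\nabla)$ on the fibers. Here stable means that all proper non-zero invariant subbundles have negative degree. This is a smooth Deligne-Mumford stack of finite type and relative dimension $2D$, with irreducible geometric generic fiber \cite{simpson,langerlie}. Its relative tangent space is $H^1_{\dR}(\ad \shV)$, on which cup product and trace define a symplectic form $\Omega$.

We recall the isomonodromy foliation. Let $(\shV,\nabla)$ be a family over an $R$-algebra $A$ and let $\xi$ be a derivation of $A$. Choose local lifts $\xi_i$ to $C_A$, and operators $D_i$ on $\shV$ which satisfy the Leibniz rule for $\xi_i$ and respect the determinant. Then
\begin{equation}
\label{cocycle}
D_i-D_j-\nabla_{\xi_i-\xi_j} \quad \mbox{and} \quad v \longmapsto [D_i,\nabla_v]-\nabla_{[\xi_i,v]} \quad (v \mbox{ vertical})
\end{equation}
form a \v{C}ech-de Rham cocycle. Its class $o(\xi) \in H^1_{\dR}(\ad \shV)$ vanishes if and only if $\nabla$ extends flatly in the direction $\xi$. For vector fields on $\shN$ which are vertical over $Y$, the map $o$ is the identification of the tangent space given above. Hence every derivation $\partial$ of $R$ has a unique lift $\tilde\partial$ to $\shN$ with $o(\tilde\partial)=0$. Over $\CC$ the flows of these lifts keep the monodromy constant, so they preserve $\Omega$.

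By a \emph{generic field} we mean a separable algebraic extension $K$ of the residue field at a generic point of $Y$ or of some $Y_p$. The derivations of $R$ extend uniquely to $K$. A point $x \in \shN(K)$ is \emph{horizontal} if $o(\partial)=0$ for all $\partial$, or equivalently if $x^* \circ \tilde\partial=\partial \circ x^*$. Suppose that $K$ has characteristic $p$ and that $\shE$ is geometrically stable on $C_K$. Then $(F^*\shE,\nabla^{\can})$ is stable by Cartier descent. It is horizontal, since the canonical connection is defined for all derivations.

\begin{lemma}
\label{unique}
A regular bundle over a generic field has at most one horizontal connection. If a bundle $\shE$ on $C$ is regular on the generic fiber and has a horizontal connection at a generic point of $Y_p$ for infinitely many $p$, then it has one on the generic fiber.
\end{lemma}
\proof Replacing $\nabla$ by $\nabla+\phi$ changes the image of $o(\partial)$ in $H^1(\ad \shE)$ by $-[\phi(\kappa_{ij})]$. So the vanishing of these images is a system of inhomogeneous linear equations for $\phi$, whose linear part is injective. This gives the uniqueness.

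For the second claim, shrink $Y$ so that $\shE$ has a connection (Weil's criterion) and the linear part has a left inverse over $R$. We obtain one connection over $R$ which is the only candidate over every generic field. Its classes $o(\partial)$ are sections of a vector bundle on $Y$. They vanish on a dense set, hence identically. \qed

\medskip
In characteristic $p$ we write $\psi(v)=\nabla_v^p-\nabla_{v^p}$ for the $p$-curvature. It is a flat section of $\ad \shV \otimes F^*\omega$.

\begin{lemma}
\label{pcurvature}
In characteristic $p$, the value of the vertical vector field $\Psi_\partial=\tilde\partial^p-\widetilde{\partial^p}$ at $(\shV,\nabla)$ is the class in $H^1_{\dR}(\ad \shV)$ of the cocycle of flat endomorphisms $\psi(\kappa_{ij})$.
\end{lemma}
\proof Work on an affine \'etale chart of $\shN$, and let $\xi_i$ be the lifts of $\tilde\partial$ given by the $\partial_i$. Choose the $D_i$ so that both terms in \eqref{cocycle} vanish. The operators $D_i^p$ satisfy the Leibniz rule for $\xi_i^p$, so they compute $o(\tilde\partial^p)=o(\Psi_\partial)$. The commutator with $D_i^p$ is the $p$-fold commutator with $D_i$. Hence the second term of \eqref{cocycle} is again zero.

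Put $v=\kappa_{ij}$, so that $D_i=D_j+\nabla_v$. Jacobson's formula says that $(a+b)^p=a^p+b^p+s(a,b)$ for a sum $s$ of iterated commutators. We have $s(D_j,\nabla_v)=\nabla_{s(\xi_j,v)}$. Therefore the first term is
$$D_i^p-D_j^p-\nabla_{\xi_i^p-\xi_j^p}=\nabla_v^p-\nabla_{v^p}=\psi(v) \, ,$$
as claimed. \qed

\medskip
We call a locally closed substack $Z \subset \shN$ an \emph{invariant stratum of type $(n,\rho)$} if it is smooth over $Y$ of relative dimension $n<2D$, if all $\tilde\partial$ are tangent to it, and if $\Omega$ has constant rank $2\rho$ on its relative tangent spaces.

\begin{lemma}
\label{dimension}
Let $Z$ be an invariant stratum of type $(n,\rho)$. After shrinking $Y$, the locus $\psi=0$ in $Z_y$ has dimension at most $\rho$ for every geometric point $y$ of positive characteristic.
\end{lemma}
\proof Let $\shP$ be the stack of triples $(\shV,\nabla,L)$, where $(\shV,\nabla)$ is a semistable connection and $L$ is a line in $\shV_{c_0}$ which lies in no proper invariant subbundle of degree zero. It is of finite type over $Y$, and its automorphism groups are $\mu_r$. Let $Z' \subseteq \shP$ be the closure of the set of triples with $(\shV,\nabla) \in Z$. Cover $Z'$ by a scheme finite over it \cite[16.6]{laumonmoretbailly} and resolve singularities in characteristic zero. After shrinking $Y$ we get a scheme $T$, smooth over $Y$, and a proper surjection $T \ra Z'$ such that the preimage of $Z$ is dense in $T$.

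For a family of bundles $\shV$ let $\theta(\shV)$ be the direct image of $c_2(\shV)$ in the second $\ell$-adic cohomology of the parameter space. We claim that $\theta^{\rho+1}=0$ on a complex generic fiber $T_\CC$. Extend $\nabla$ to a $C^\infty$-connection on $C_\CC \times T_\CC$, with curvature $G$. The component of $G$ along the curve vanishes. For a tangent vector $\xi$ of $T_\CC$, the contraction $\iota_\xi G$ restricts on the curve to a closed form which represents the deformation class of $\xi$. Hence the two-form $\int_C \tr(G \wedge G)$, which represents a non-zero multiple of $\theta$, is a constant multiple of the cup product of the deformation classes. So on a dense open set it is a multiple of the pull-back of $\Omega|_Z$. Its $(\rho+1)$-th power therefore vanishes, and this proves the claim. By generic base change \cite{deligne} we may shrink $Y$ so that $\theta^{\rho+1}=0$ in $H^{2\rho+2}(T_y,\QQ_\ell)$ for all geometric points $y$.

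Suppose now that the locus $\psi=0$ in $Z_y$ has dimension greater than $\rho$. Cartier descent identifies it with a family of stable bundles on the Frobenius twist $C_y^{(p)}$. Consider the pairs $(\shE,L)$ on this curve where $\shE$ is semistable and the line $L$ lies in no proper subbundle of degree zero. These are the stable parabolic bundles for a small weight for which semistability implies stability. So they form a proper Deligne-Mumford stack \cite{mehtaseshadri}, and Frobenius pull-back maps all of it to $\shP_y$. Taking a closure and a suitable cover, we find a projective variety $B$ of dimension $\rho+1$ with a family $(\shE,L)$ such that $B$ is generically finite over its image in the moduli space of semistable bundles, and such that the map $B \ra \shP_y$ lifts to $T_y$.

The class $\theta(\shE)$ is the pull-back of the ample determinant class of the moduli space. Thus $\theta(\shE)^{\rho+1}>0$. The relative Frobenius of the curve has degree $p$, so it multiplies $\theta$ by $p$. Hence $\theta^{\rho+1}$ has non-zero pull-back from $T_y$ to $B$, a contradiction. \qed

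\medskip
In characteristic $p$ the coefficients $h(\psi)$ of the characteristic polynomial of $\psi$ lie in the space $\shB^p \subseteq \bigoplus_i H^0(\omega^{pi})$ of $p$-th powers of elements of $\shB$. The same holds for a $\lambda$-connection, with $\psi(v)=\nabla_v^p-\lambda^{p-1}\nabla_{v^p}$. For $\lambda=0$ one gets the $p$-th power of the Hitchin map. The map $(h,\lambda)$ from the moduli space of semistable $\lambda$-connections to $\shB^p \times \mathbb{A}^1$ is proper \cite{langerlie,decataldozhang}.

\begin{lemma}
\label{notdominant}
Let $Z$ be an invariant stratum. After shrinking $Y$, the set $h(Z_y)$ is not dense in $\shB^p$ for any geometric point $y$ of positive characteristic.
\end{lemma}
\proof Let $\shH \ra Y \times \mathbb{A}^1$ be the stack of semistable $\lambda$-connections. Let $\bar Z$ be the closure of the set of all $(\shV,\lambda\nabla)$ with $(\shV,\nabla) \in Z$ and $\lambda \neq 0$, and let $Z_0$ be its part over $\lambda=0$. We first show that on a complex generic fiber $Z_0$ does not dominate $\shB$ under the Hitchin map.

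Regluing a $\lambda$-connection by the operators $1+\epsilon\nabla_{\kappa_{ij}}$ extends the vector field $\lambda\tilde\partial$ to the stable locus of $\shH$. On $\lambda=0$ the extension is, up to sign, the field $H_\partial$ given by the cocycle $\phi(\kappa_{ij})$, see also \cite{chen}. It is tangent to the Hitchin fibers, and in characteristic zero it is tangent to the reduced structure of $Z_0$. Since a regular bundle exists, we can choose $\partial$ with $H_\partial \neq 0$.

The generic Hitchin fiber $P$ is a torsor under an abelian variety of dimension $D$ over $\CC(\shB)$. It has Picard number one over this field. Indeed, the cotangent bundle of the moduli space of stable bundles has Picard group $\ZZ$ \cite{drezetnarasimhan}, and for $g \geq 3$ it meets $P$ in an open subset whose complement has codimension at least two \cite{bnr}. Let $A \neq 0$ be the smallest abelian subvariety whose Lie algebra contains $H_\partial$. It is defined over $\CC(\shB)$. The fibration $P \ra P/A$ must be constant, so $A$ is the whole abelian variety. A closed subvariety of $P$ tangent to $H_\partial$ is stable under $A$, hence it is empty or equal to $P$. Since $Z_0$ has relative dimension less than $2D$, it does not meet $P$.

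Shrink $Y$ so that no fiber of $Z_0$ dominates $\shB$. If $h(Z_y)$ were dense, then $\bar Z_y$ would map onto $\shB^p \times \mathbb{A}^1$ by properness. At $\lambda=0$ this would say that $Z_{0,y}$ maps onto $\shB$. \qed

\begin{proposition}
\label{key}
Let $Z$ be an invariant stratum of type $(n,\rho)$ with $n>0$. After shrinking $Y$, no fiber $Z_y$ in positive characteristic contains a point $(F^*\shE,\nabla^{\can})$ with $\shE$ regular.
\end{proposition}
\proof Shrink $Y$ as in Lemmas \ref{dimension} and \ref{notdominant}, and suppose that $x \in Z_y$ is such a point, over the algebraically closed field $k$. The flat sections of $F^*\ad \shE \otimes F^*\omega$ form the subspace $F^*W$. Likewise $F^*$ identifies $H^1(\ad \shE)$, $p$-linearly, with a subspace $V \subset H^1_{\dR}(F^*\ad \shE)$, the first step of the conjugate filtration. This subspace is isotropic for $\Omega$, because the cup product of two of its classes comes from the second Zariski cohomology of a sheaf on the curve. Since $\Omega$ has rank $2\rho$ on $T_xZ_y$, we get
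\begin{equation}
\label{upper}
\dim (V \cap T_xZ_y) \leq n-\rho \, .
\end{equation}

Pass to a connected affine \'etale chart of $Z_y$ around $x$. Fix a large effective divisor $\Delta$ on the curve. Then $\psi$ is a section of the vector bundle with fibers $H^0(\ad \shV \otimes \omega^p(\Delta))$. By Lemma \ref{dimension} the ideal $I$ of its zero scheme has height at least $n-\rho>0$. The blow-up of $I$ lies in the associated projective bundle. Let $\Lambda$ be the affine cone over its fiber at $x$. The dimension of $\Lambda$ is the analytic spread of $I$, which is at least the height, so
\begin{equation}
\label{lower}
\dim \Lambda \geq n-\rho>0 \, .
\end{equation}
Every line in $\Lambda$ arises from an arc $\Spec k[[t]] \ra Z_y$ through $x$. Along the arc we have $\psi=t^m\psi'$ with $m \geq 1$, and $\psi'(0)$ spans the line. As $\psi'$ is flat, $\psi'(0)=F^*\phi$ for some $\phi \in W$. Hence $\Lambda \subseteq F^*W$.

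The field $\Psi_\partial$ is tangent to $Z_y$, because $\tilde\partial$ and $\widetilde{\partial^p}$ preserve the ideal of $Z$. By Lemma \ref{pcurvature} it equals $t^m[\psi'(\kappa_{ij})]$ along the arc. The tangent bundle of $Z_y$ is a subbundle of that of $\shN_y$. So we may divide by $t^m$ and put $t=0$, and we obtain
\begin{equation}
\label{inclusion}
F^*[\phi(\kappa_{ij})] \in V \cap T_xZ_y \quad \mbox{for all } F^*\phi \in \Lambda \mbox{ and all } \partial \, .
\end{equation}

By Lemma \ref{notdominant} there is a non-zero polynomial on $\shB^p$ which vanishes on $h(Z_y)$. Its weighted homogeneous part of lowest degree vanishes on $h(\Lambda)$, as the lowest power of $t$ along each arc shows. But $h(F^*W)=\shB^p$, since $\shE$ is very stable. Therefore $\dim \Lambda<D$, and so $n-\rho<D$.

Let $W_1 \subseteq W$ be the span of all $\phi$ with $F^*\phi \in \Lambda$. Let $W_2 \subseteq W$ be the annihilator of the subspace of $H^1(\ad \shE)$ which corresponds to $V \cap T_xZ_y$. By \eqref{lower} and \eqref{upper} we have
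$$\dim W_1 \geq n-\rho>0 \quad \mbox{and} \quad \dim W_2 \geq D-(n-\rho)>0 \, .$$
By \eqref{inclusion} we have $Q_\partial(W_1,W_2)=0$ for all $\partial$. This contradicts regularity. \qed

\begin{corollary}
\label{step}
After shrinking $Y$ there is a substack $\Sigma \subset \shN$, \'etale and of finite type over $Y$, with the following property. If $\shE$ is a regular bundle over a generic field $K$ of positive characteristic, then $F^*\shE$ is regular or $(F^*\shE,\nabla^{\can})$ lies in $\Sigma$.
\end{corollary}
\proof Let $X \subset \shN$ be the closed set of connections whose underlying bundle is not regular. Let $X' \subseteq X$ be defined by the ideal of $X$ together with all its iterated derivatives under the $\tilde\partial$. A horizontal point of $X$ lies in $X'$, since $x^*(\tilde\partial f)=\partial(x^*f)$ for every local function $f$.

The generic fiber of $X'$ has dimension less than $2D$, because a regular bundle in characteristic zero carries a connection. Over $\CC$ the local flows of the $\tilde\partial$ preserve $X'$ and $\Omega$. Hence they preserve the components of $X'$, their singular loci, and the loci where the rank of $\Omega$ drops. By noetherian induction and after shrinking $Y$, the set $X'$ is a finite disjoint union of invariant strata. Apply Proposition \ref{key} to those of positive relative dimension, and let $\Sigma$ be the union of the others. As $(F^*\shE,\nabla^{\can})$ is horizontal, the claim follows. \qed

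\medskip
It remains to deal with $\Sigma$. Let $K$ be a generic field of characteristic $p$. We say that a horizontal point of $\shN(K)$ \emph{lifts} if it is induced by a bundle with an integrable connection over $\ZZ_p$ on $C \times_Y \mathfrak{Y}$. Here $\mathfrak{Y}$ is a formal scheme, \'etale over the $p$-adic completion of $Y$, whose special fiber is integral with function field inside $K$. The points of $\Sigma(K)$ lift, since $\Sigma$ is \'etale over $Y$ and tangent to the $\tilde\partial$. The extended connection is integrable because a stable connection has no non-zero flat trace-free endomorphism.

We use Berthelot's Frobenius descent \cite[Th\'eor\`eme 2.3.6]{berthelot}. On a smooth scheme over $\ZZ/p^m$, with $p$ odd, it gives an equivalence $F^*$ from modules with integrable connection to modules over the ring $\shD^{(1)}$ of differential operators of level one. The equivalence is compatible with reduction and with tensor products, and locally it is the pull-back by a lift of the Frobenius. In local coordinates $z_i$ the ring $\shD^{(1)}$ is generated by the functions, the $\partial/\partial z_i$ and the divided powers $(\partial/\partial z_i)^p/p!$.

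\begin{lemma}
\label{descent}
Let $\shE$ be a geometrically stable bundle over a generic field $K$ of characteristic $p$. If $(F^*\shE,\nabla^{\can})$ lifts, then $\shE$ has a horizontal connection which lifts.
\end{lemma}
\proof Let $\shV$ be a lift. An extension of a stable connection to all derivations is unique. So the reduction of $\shV$ modulo $p$ induces the canonical connection in all directions, and its $p$-curvature vanishes. Thus the operators $(\nabla_{\partial/\partial z_i})^p$ on $\shV$ are divisible by $p$. As $\shV$ has no $p$-torsion, it is a $\shD^{(1)}$-module. Hence $\shV=F^*\shV'$ for a module $\shV'$ with integrable connection. This module is locally free by faithful flatness, and its determinant is trivial as a connection. Its reduction modulo $p$ is the Cartier descent of $\shV/p\shV$, so it induces $\shE$. \qed

\begin{theorem}
\label{criterion}
Let $\shE$ be a bundle on $C$ which is regular on the generic fiber. Then $\shE$ is strongly stable modulo almost all primes, or it has a horizontal connection on the generic fiber.
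\end{theorem}
\proof Shrink $Y$ so that Corollary \ref{step} holds and $\shE$ is regular on all fibers. Let $K$ be the residue field at a generic point of $Y_p$, and put $\shE_e=F^{e*}\shE_K$. Suppose that some $\shE_e$ is not geometrically stable, and let $e \geq 1$ be minimal such that $\shE_e$ is not regular. By Corollary \ref{step} the point $(\shE_e,\nabla^{\can})$ lies in $\Sigma$, so it lifts.

By Lemma \ref{descent} the bundle $\shE_{e-1}$ has a horizontal connection which lifts. If $e \geq 2$, this is the canonical connection by Lemma \ref{unique}, and we can repeat the step. In the end we find a horizontal connection on $\shE_K$. If this happens for infinitely many $p$, then Lemma \ref{unique} gives a horizontal connection in characteristic zero. \qed

\section{Regular bundles on the generic curve}

We now show that the criterion applies to the generic curve. From here on $Y$ is smooth over $\shM_g$. Then the Kodaira-Spencer classes span the dual of $H^0(\omega^2)$. So $Q_\partial(W_1,W_2)=0$ for all $\partial$ means that $\tr(\phi_1\phi_2)=0$ for all $\phi_1 \in W_1$ and $\phi_2 \in W_2$.

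\begin{proposition}
\label{pencil}
Let $\shE$ be a very stable bundle on a complex fiber such that $\ad \shE$ is stable. Suppose that there is a line bundle $A$ of degree $g-1$ with $h^0(A) \geq 2$ and $H^0(\ad \shE \otimes A)=0$. Then $\shE$ is regular.
\end{proposition}
\proof Let $\shF \subset \ad \shE$ be a subbundle of rank $s$ with $0<s<r^2-1$, so that $\deg \shF<0$. We claim that $h^0(\shF \otimes \omega)<s(g-1)$.

Choose a pencil of divisors $\Delta_u \in |A|$, $u \in \PP^1$. The spaces $H^0((\shF \otimes \omega)|_{\Delta_u})$ form a bundle of rank $s(g-1)$ on $\PP^1$. It is the direct image of the cokernel of
$$(\shF \otimes \omega \otimes A^{-1}) \boxtimes \O(-1) \longrightarrow (\shF \otimes \omega) \boxtimes \O \, ,$$
so its degree is $\chi(\shF \otimes \omega \otimes A^{-1})=\deg \shF<0$. Riemann-Roch and Serre duality give $H^0(\ad \shE \otimes \omega \otimes A^{-1})=0$. Hence $H^0(\shF \otimes \omega)$ injects into every fiber of this bundle. The bundle is not trivial, and the claim follows.

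Now let $W_1,W_2$ be non-zero subspaces with $\tr(W_1W_2)=0$. They generically generate subbundles $\shF_1 \otimes \omega$ and $\shF_2 \otimes \omega$, where $\shF_1$ and $\shF_2$ are orthogonal in $\ad \shE$. Their ranks are positive and add up to at most $r^2-1$. By the claim, $\dim W_1+\dim W_2<D$. \qed

\begin{lemma}
\label{existence}
For all $g \geq 3$ and $r \geq 2$ there exist a smooth complex curve of genus $g$, a bundle $\shE$ and a line bundle $A$ as in Proposition \ref{pencil}.
\end{lemma}
\proof For general $x_1,\ldots,x_g \in \CC$ let $C_0$ be the nodal curve obtained from $\PP^1$ by gluing $x_i$ to $-x_i$. It is the double cover $y^2=u\prod_i(u-x_i^2)^2$ of the line with coordinate $u=x^2$. Let $A_0$ be the pull-back of $\O(1)$ from this line.

Take $\alpha,\beta \in \mathrm{GL}_r(\CC)$ with $\alpha\beta=\zeta\beta\alpha$ for a primitive $r$-th root of unity $\zeta$. Glue the trivial bundle at the nodes by $\alpha,\beta,\alpha\beta,1,\ldots,1$, and call the result $\shE_0$. Then $\ad \shE_0$ is the sum of the $r^2-1$ line bundles $L$ with gluing constants $\chi_1,\chi_2,\chi_3,1,\ldots,1$, where $(\chi_1,\chi_2) \neq (1,1)$ is a pair of $r$-th roots of unity and $\chi_3=\chi_1\chi_2$.

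A section of $L \otimes A_0$ is a polynomial $a+bx+cx^2$ which satisfies in particular
$$(1-\chi_i)a+(1+\chi_i)x_ib+(1-\chi_i)x_i^2c=0 \, , \qquad i=1,2,3 \, .$$
For $\{i,j,k\}=\{1,2,3\}$ the coefficient of $x_jx_k^2$ in the determinant of this system is $\pm(1-\chi_i)(1+\chi_j)(1-\chi_k)$. If some $\chi_j=1$, then the other two are different from $1$. If none is $1$, then some $\chi_j \neq -1$, because $\chi_3=\chi_1\chi_2$. In both cases the determinant is not zero, so $H^0(L \otimes A_0)=0$ and $h^1(L \otimes A_0)=g-3$. Adding $g-3$ general points to $A_0$ lowers $h^1$ each time and creates no sections.

Now smooth $C_0$ as a double cover, and deform $\shE_0$ and the points with it, which is unobstructed on a curve. We get a smooth curve, a line bundle $A$ of degree $g-1$ with $h^0(A) \geq 2$, and a bundle $\shE$ of degree zero with $H^0(\ad \shE \otimes A)=0$. After a twist its determinant is trivial. The stack of such bundles is irreducible, so the vanishing holds for the general one. The general bundle is very stable \cite{laumon}. Its adjoint bundle is stable, as one sees from a representation of the fundamental group with dense image in $\mathrm{SU}(r)$. \qed

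\begin{corollary}
\label{generic}
On a very general curve of genus $g \geq 3$ the regular bundles form a dense open subset of the moduli space of stable bundles.
\end{corollary}
\proof The regular bundles form an open substack of the stack of stable bundles over $\shM_g$, and it is non-empty by Proposition \ref{pencil} and Lemma \ref{existence}. This stack is smooth over $\shM_g$ with irreducible fibers. So the open substack is dense in the generic fiber. \qed

\section{Using complete families of curves}

To finish the proof of the theorem in the introduction we have to remove the second alternative in Theorem \ref{criterion}. Take $Y$ \'etale over $\shM_g$, and write the given very general curve as the fiber $C_\CC$ for an embedding $R \subset \CC$. Fix $\Sigma$ as in Corollary \ref{step}, and let $N$ bound the number of points in its geometric fibers.

\begin{lemma}
\label{orbit}
Let $\shE$ be a regular bundle on $C_\CC$ which is not strongly stable modulo almost all primes. Then $\shE$ carries a connection whose monodromy representation has an orbit of at most $N$ elements under $\pi_1(Y(\CC))$.
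\end{lemma}
\proof Choose a model of $\shE$ over a scheme $Y'$ which is smooth over $Y$. After shrinking $Y'$, Theorem \ref{criterion} gives a map $Y' \ra \shN$ which is tangent to the isomonodromy foliation. Its image is therefore generically finite over $Y$. We may shrink $Y$, since this changes neither $N$ nor the orbit. So we may assume that the coarse space $Y''$ of the closure of the image is finite and \'etale over $Y$ and that it parametrizes regular bundles.

The geometric components of $Y''_\QQ$ all have the same degree $\delta$ over their images in $Y$, and $\delta$ is the size of the orbit. For almost all $p$ the geometric components of $Y''_p$ have degree $\delta$ as well. Choose such a $p$ and a generic point of $Y''_p$ at which the bundle is not strongly stable. Let $K$ be a separable closure of the residue field at its image in $Y$. We obtain at least $\delta$ distinct horizontal points of $\shN(K)$ which are Galois conjugate.

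The underlying bundles are regular. Being conjugate, they have the same first exponent $e$ for which the $e$-th Frobenius pull-back is not regular. On horizontal points with regular bundle, the map $(\shV,\nabla) \mapsto (F^*\shV,\nabla^{\can})$ is injective: Cartier descent recovers $\shV$, and Lemma \ref{unique} recovers $\nabla$. Applying this map $e$ times yields $\delta$ distinct points, and they lie in $\Sigma(K)$ by Corollary \ref{step}. Hence $\delta \leq N$. \qed

\begin{lemma}
\label{complete}
Let $C$ be a complex curve of genus $g \geq 3$ and let $\Gamma$ be a subgroup of finite index in its mapping class group. The stable bundles on $C$ which carry a connection with monodromy fixed by $\Gamma$ are not Zariski dense in the moduli space.
\end{lemma}
\proof For $g \geq 3$ the boundary of $\shM_g$ in the Satake compactification has codimension at least two. So there is a non-isotrivial smooth family $f \colon X \ra B$ over a smooth projective curve which has $C$ as a fiber. After a finite base change its monodromy lies in $\Gamma$. The Hodge class is ample, so $\deg f_*\omega_{X/B}>0$.

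The monodromy of a connection on a stable bundle is irreducible. If it is fixed by $\Gamma$, then by Schur's lemma its projectivization extends to a homomorphism $\pi_1(X) \ra \mathrm{PGL}_r(\CC)$. The framed flat $\mathrm{PGL}_r$-bundles on $X$ are parametrized by a scheme of finite type \cite{simpson}. Suppose that the bundles in question are dense. By generic smoothness there is then a flat $\mathrm{PGL}_r$-bundle $P$ on $X$, stable on $C$, such that $H^1(X,\ad P) \ra H^1(C,\ad P|_C)$ is surjective.

Hence $R^1f_*\ad P$ is generically generated by global sections, so its degree is non-negative. On the other hand $f_*\ad P=0$, and the rational Chern classes of $\ad P$ vanish. So Grothendieck-Riemann-Roch gives
$$\deg R^1f_*\ad P=-(r^2-1)\deg f_*\omega_{X/B}<0 \, ,$$
a contradiction. \qed

\begin{theorem}
\label{main}
On a very general complex curve of genus $g \geq 3$ there is, for every $r \geq 2$, a dense Zariski open set $U$ of stable bundles of rank $r$ with trivial determinant, all of which are strongly stable modulo almost all primes.
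\end{theorem}
\proof The image of $\pi_1(Y(\CC))$ in the mapping class group has finite index and is finitely generated. Hence the intersection $\Gamma$ of its subgroups of index at most $N$ has finite index. Let $U$ be the set of regular bundles minus the closure of the set in Lemma \ref{complete}. It is open and dense by Corollary \ref{generic} and Lemma \ref{complete}. It has the required property by Lemma \ref{orbit}. \qed

\begin{remark}
It is not enough in Theorem \ref{criterion} that the curve moves. Pull back the bundle $\Syz(X^2,Y^2,Z^2)(3)$ of \cite{brenner} from the Fermat quintic to a family of covers with moving branch points. The result is semistable in characteristic zero, and it is not strongly semistable for $p \equiv 2 \bmod 5$. Here the Higgs fields which come from the quintic lie in the kernel of all the $Q_\partial$.
\end{remark}

\begin{remark}
The points of $S$ which we have found are generic points of the fibers over $\Spec \ZZ$. Langer \cite{langersurvey} discusses the variant of Miyaoka's problem in which only closed points are allowed. Our argument does not reach it, for the same reason that it does not reach number fields: these residue fields have no non-zero derivations.
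\end{remark}

\begin{thebibliography}{99}

\bibitem{bnr} A. Beauville, M. S. Narasimhan, S. Ramanan, \emph{Spectral curves and the generalised theta divisor}, J. Reine Angew. Math. 398 (1989), 169--179.

\bibitem{berthelot} P. Berthelot, \emph{$\shD$-modules arithm\'etiques II. Descente par Frobenius}, M\'em. Soc. Math. Fr. 81 (2000).

\bibitem{brenner} H. Brenner, \emph{On a problem of Miyaoka}, arXiv:math/0407475.

\bibitem{brinkmannkaid} D. Brinkmann, A. Kaid, \emph{Rank-2 syzygy bundles on Fermat curves and an application to Hilbert-Kunz functions}, arXiv:1410.0872.

\bibitem{decataldozhang} M. A. de Cataldo, S. Zhang, \emph{Projective completion of moduli of $t$-connections on curves in positive and mixed characteristic}, Adv. Math. 401 (2022).

\bibitem{chen} T. Chen, \emph{The associated map of the nonabelian Gauss-Manin connection}, Cent. Eur. J. Math. 10 (2012), 1407--1421.

\bibitem{deligne} P. Deligne, \emph{Th\'eor\`emes de finitude en cohomologie $\ell$-adique}, in: SGA $4\frac12$, Lecture Notes in Math. 569, Springer, 1977.

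\bibitem{drezetnarasimhan} J.-M. Drezet, M. S. Narasimhan, \emph{Groupe de Picard des vari\'et\'es de modules de fibr\'es semi-stables sur les courbes alg\'ebriques}, Invent. Math. 97 (1989), 53--94.

\bibitem{ducrohetmehta} L. Ducrohet, V. B. Mehta, \emph{Density of vector bundles periodic under the action of Frobenius}, Bull. Sci. Math. 134 (2010), 454--460.

\bibitem{lamlitt} Y. H. J. Lam, D. Litt, \emph{$p$-curvature and non-abelian cohomology}, arXiv:2601.07933.

\bibitem{landesmanlitt} A. Landesman, D. Litt, \emph{Geometric local systems on very general curves and isomonodromy}, J. Amer. Math. Soc. 37 (2024), 683--729.

\bibitem{langersurvey} A. Langer, \emph{On positivity and semistability of vector bundles in finite and mixed characteristics}, arXiv:1301.4450.

\bibitem{langerlie} A. Langer, \emph{Semistable modules over Lie algebroids in positive characteristic}, Doc. Math. 19 (2014), 509--540.

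\bibitem{langerreduction} A. Langer, \emph{Stability of vector bundles and reduction mod $p$}, arXiv:2610.14276.

\bibitem{laumon} G. Laumon, \emph{Un analogue global du c\^one nilpotent}, Duke Math. J. 57 (1988), 647--671.

\bibitem{laumonmoretbailly} G. Laumon, L. Moret-Bailly, \emph{Champs alg\'ebriques}, Springer, 2000.

\bibitem{mehtaseshadri} V. B. Mehta, C. S. Seshadri, \emph{Moduli of vector bundles on curves with parabolic structures}, Math. Ann. 248 (1980), 205--239.

\bibitem{miyaoka} Y. Miyaoka, \emph{The Chern classes and Kodaira dimension of a minimal variety}, in: Algebraic Geometry, Sendai 1985, Adv. Stud. Pure Math. 10 (1987), 449--476.

\bibitem{shepherdbarron} N. I. Shepherd-Barron, \emph{Semi-stability and reduction mod $p$}, Topology 37 (1998), 659--664.

\bibitem{simpson} C. Simpson, \emph{Moduli of representations of the fundamental group of a smooth projective variety I, II}, Publ. Math. IH\'ES 79 (1994), 47--129, and 80 (1994), 5--79.

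\end{thebibliography}

\end{document}
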